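\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fS}{\mathfrak S}

\begin{document}

\title{Prime numbers and distal flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a prime number theorem for every ergodic H\"older extension, by a compact connected Lie group, of a Diophantine nilflow or unipotent affine map of a torus: every orbit is equidistributed at prime times. The H\"older exponent is arbitrary. These distal flows include skew products of the $2$-torus, for which the theorem of Kanigowski, Lema\'nczyk and Radziwi\l\l\ requires analyticity, and nonlinear Furstenberg transformations of tori of every dimension.
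\end{abstract}

\maketitle

\section{Introduction}

Let $\mathscr X=(T,X)$ be a flow, with $X$ compact metric and $T$ a homeomorphism preserving a probability measure $m$. We say that $\mathscr X$ satisfies the \emph{prime number theorem} if
\begin{equation}\label{PNT}
\frac1{\pi(N)}\sum_{p\le N}f(T^p\omega)\to\int_X f\,dm,\qquad N\to\infty,
\end{equation}
for every $f\in C(X)$ and \emph{every} $\omega\in X$. This is the companion of Sarnak's M\"obius Disjointness Conjecture \cite{Sar}, and it has proved much harder. Sums against $\mu$ can be attacked through small prime factors, while (\ref{PNT}) calls for bilinear estimates in which both variables are large.

Liu and Sarnak \cite{LiuSar} began the study of these questions for nonlinear distal flows. By Furstenberg's theorem \cite{Fur63} minimal distal flows are towers of isometric extensions, and the simplest nonlinear tower is
\begin{equation}\label{skew}
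T(x,y)=(x+\alpha,\ y+\varphi(x)),\qquad (x,y)\in\T^2 .
\end{equation}
M\"obius disjointness for (\ref{skew}) was proved in \cite{LiuSar} and \cite{Wan} for analytic $\varphi$, and then under weaker smoothness conditions in \cite{HWY}, \cite{KLR1}, \cite{Fav}. Less is known about primes. The prime number theorem holds for totally ergodic rotations, unipotent affine maps and nilflows, by the work of Vinogradov, Rhin \cite{Rhi}, and Green and Tao \cite{GT2}. Kanigowski, Lema\'nczyk and Radziwi\l\l\ \cite{KLR2} proved it for uniquely ergodic flows (\ref{skew}) with $\varphi$ real analytic of mean zero. They also showed that it can fail when $\varphi$ is only continuous.

We shall use the following weak Diophantine condition on $\alpha\in\T^r$:
\begin{equation}\label{Dio}
\text{for each }\ve>0,\quad \|k\cdot\alpha\|\ge \exp(-|k|^{\ve})\quad\text{for all but finitely many }k\in\Z^r .
\end{equation}
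Here $\|\cdot\|$ is the distance to $\Z$. The vectors which violate (\ref{Dio}) form a set of Hausdorff dimension $r-1$. For $r=1$ the condition holds for all Diophantine numbers and for many Liouville numbers. Throughout, $m$ is Haar measure.

\begin{theorem}\label{thm1}
Let $\varphi:\T\to\T$ be H\"older continuous with any positive exponent, and suppose that the flow (\ref{skew}) is ergodic. Then every orbit is dense at prime times. If $\alpha$ satisfies (\ref{Dio}), the flow satisfies the prime number theorem.
\end{theorem}

Our main result allows a tower of any height below the nonlinear extension. By a \emph{homogeneous base} we mean a flow $(S,Y)$ of one of two kinds.
\begin{itemize}
\item[(I)] $Y=\T^d$ and $Sy=Ay+\beta$, where $A\in GL_d(\Z)$ is unipotent.
\item[(II)] $Y=G/\Gamma$ and $Sy=ay$, where $G$ is a connected, simply connected nilpotent Lie group, $\Gamma$ is a lattice, and $a\in G$.
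\end{itemize}
Each has a canonical factor which is the rotation of a torus $\T^r$ by a vector $\alpha$, called its \emph{frequency}. In case (I) this torus is dual to the lattice of characters $k\in\Z^d$ with $kA=k$. In case (II) it is $G/[G,G]\Gamma$. Given a compact connected Lie group $K$ and a map $\varphi:Y\to K$, we define a distal flow on $Y\times K$ by
\begin{equation}\label{ext}
T(y,g)=(Sy,\ \varphi(y)g).
\end{equation}

\begin{theorem}\label{thm2}
Let $(S,Y)$ be a homogeneous base whose frequency satisfies (\ref{Dio}), and let $\varphi:Y\to K$ be H\"older continuous. Then the flow (\ref{ext}) satisfies the prime number theorem if and only if it is ergodic.
\end{theorem}

No rigidity or rate of mixing is assumed, and the flow may have eigenfunctions which are only measurable. For Furstenberg's transformations \cite{Fur61} ergodicity is automatic, and we obtain the following.

\begin{theorem}\label{thm3}
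Let $d\ge2$, let $\alpha$ be irrational, let $h:\T^{d-1}\to\R$ be Lipschitz, and put
\[
T(x_1,\dots,x_d)=\big(x_1+\alpha,\ x_2+x_1,\ \dots,\ x_d+x_{d-1}+h(x_1,\dots,x_{d-1})\big).
\]
Then every orbit is dense in $\T^d$ at prime times. If $\alpha$ satisfies (\ref{Dio}), then $(T,\T^d)$ satisfies the prime number theorem.
\end{theorem}

For example, the numbers $\sum_{j<p}\big(\sqrt2j^2+\cos(2\pi\sqrt2j^2)\big)$ are equidistributed modulo $1$ as $p$ runs over the primes. The proof gives more than (\ref{PNT}): observables of mean zero already cancel over the primes in almost all intervals of length $(\log N)^{O(1)}$ (Proposition~\ref{main}). On the other hand we obtain no rate, and we do not reach towers with two nonhomogeneous levels. We have removed (\ref{Dio}) only from the two density assertions, so Theorem~\ref{thm1} does not contain the theorem of \cite{KLR2}.

Here is an outline of the proof. In \S2 a sieve reduces the theorems to a linear and a bilinear estimate. What we use about (\ref{ext}) is that the correlation of an observable at times $n+h$ and $n$ is a function on the base. Cauchy's inequality over short intervals turns a bilinear sum into a sum over solutions of $mn'-m'n=h$, which we read as a quadratic form on a graph with vertices $(m,n)$. This regrouping, and the parametrization of walks in the graph by $SL_2(\Z)$, are borrowed from the determinant method for shifted primes of \cite{OAI}, \cite{LWW}, \cite{Hug}; we use none of the results of those papers. There the cancellation is produced with the help of small prime divisors of a shifted integer, and here it comes from the flow. The four edges of a $4$-cycle sample the base at four distant times, and in \S3 we show that these samples are nearly independent. The orbit can then be replaced by its spectral measure, and all that is needed of this measure is that it has no rational atoms. This is carried out for linear sums in \S4 and for bilinear sums in \S5. Since ergodicity gives no rate, sieve weights have to be kept throughout. The theorems are deduced in \S6, and two appendices record the standard tools.

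We write $e(x)=e^{2\pi ix}$, $L=\log N$, and $n\sim M$ for $M<n\le2M$. The divisor function is $\tau$, and $c_q$ is the Ramanujan sum. Exponents written $O(1)$ are absolute. The letter $C$ denotes constants depending on the flow and the observable.

\section{Theorem \ref{thm2}: reduction}

\subsection{Observables}
In \S\S2--5 the flow (\ref{ext}) is ergodic, and (\ref{Dio}) is not assumed. The base is then totally ergodic, being an ergodic flow of type (I) or (II) on a connected space. So is $T$. Indeed, let $F$ be an eigenfunction whose eigenvalue is a root of unity. Right translations by $K$ commute with $T$, so they act on $F$ by a character. A power of $F$ is constant, so this character has finite order, and it is trivial since $K$ is connected. Hence $F$ comes from the base and is constant.

By the Peter--Weyl theorem it suffices to consider matrix valued functions
\[
f(y,g)=\psi(y)\varrho(g),\qquad \int f\,dm=0,\qquad |f|\le1,
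\]
where $\psi$ is Lipschitz, $\varrho$ is an irreducible unitary representation of $K$, and matrices carry the Hilbert--Schmidt inner product. Fix $\omega=(y,g)$ and put $\xi(n)=f(T^n\omega)$. Write $T^h(y,g)=(S^hy,\varphi_h(y)g)$. Then
\begin{equation}\label{corr}
\langle\xi(n+h),\xi(n)\rangle=\Phi_h(S^ny),\qquad
\Phi_h=(\psi\circ S^h)\,\overline\psi\,\operatorname{tr}\varrho(\varphi_h).
\end{equation}
The Lipschitz constant of $S^h$ grows polynomially in $h$. Hence $|\Phi_h|\le1$, and $\Phi_h$ has H\"older norm $O((1+|h|)^C)$ for a fixed exponent. Moreover
\begin{equation}\label{spec}
\rho(h):=\int_Y\Phi_h=\int\langle f\circ T^h,f\rangle\,dm=\int_\T e(h\theta)\,d\sigma(\theta),
\end{equation}
where $\sigma$ is a finite positive measure. By total ergodicity, \emph{$\sigma$ gives no mass to the rationals}.

\subsection{Short intervals}
Put $H=[L^{C_1}]$, where $C_1$ is a sufficiently large absolute constant. For a finitely supported function $F$ on $\Z$ define the seminorm
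\[
\cS(F)=\frac1H\sum_{x\in\Z}\bigg|\sum_{x<n\le x+H}F(n)\xi(n)\bigg| .
\]
Then $|\sum F(n)\xi(n)|\le\cS(F)\le\sum|F(n)|$. Let $W(h)=\max(1-|h|/H,0)$. If $F$ is supported in an interval of length $O(N)$, Cauchy's inequality gives
\begin{equation}\label{CS}
\cS(F)^2\ll\frac NH\sum_{n,n'}W(n-n')F(n)\overline{F(n')}\langle\xi(n),\xi(n')\rangle .
\end{equation}

\begin{proposition}\label{main}
There is a constant $B$, depending on the flow and on $f$, with the following property. Let $N\to\infty$ through values for which
\begin{equation}\label{DB}
\|k\cdot\alpha\|>L^B/N\qquad\text{for all }k\in\Z^r\text{ with }0<|k|\le L^B .
\end{equation}
If $F$ is the indicator function of the primes $p\sim N$, then $\cS(F)=o(N/L)$.
\end{proposition}

We assume (\ref{DB}) until the end of \S5.

\subsection{The sieve}
Call an integer \emph{$\delta$-rough} if it has no prime factor below $N^\delta$. The following weights are constructed in Appendix~I.

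\begin{lemma}\label{sieve}
Fix $0<\kappa\le1/4$ and $s\ge2$. Put $\delta=\kappa/(2s)$ and $V=\prod_{p<N^\delta}(1-1/p)$, and let $1_\delta$ be the indicator function of the $\delta$-rough integers. There is a function
\[
\nu(n)=\sum_{d\mid n}\lambda_d=\sum_q\widehat\nu(q)c_q(n),
\]
with $\lambda_d$ and $\widehat\nu(q)$ real and supported on squarefree integers up to $N^\kappa$, such that
\[
\nu\ge V^{-1}1_\delta,\qquad \lambda_d\ll L,\qquad \widehat\nu(q)\ll_\ve q^{\ve-1},
\]
and $\sum_{n\sim N}(\nu(n)-V^{-1}1_\delta(n))\ll e^{-s}N$ for large $N$, the last implied constant being absolute.
\end{lemma}

In particular $\nu(n)\ll L\tau(n)$, so fixed moments of $\nu$ are bounded by powers of $L$.

\begin{proposition}\label{typeI}
With $\nu$ as in Lemma~\ref{sieve}, we have $\cS(\nu1_{(N,2N]})=o(N)$.
\end{proposition}

\begin{proposition}\label{typeII}
Fix $0<\delta<1/10$. Suppose that $M_1M_2\asymp N$ and $N^\delta\ll M_1\ll N^{1/2-\delta}$. Let $|a_m|,|b_n|\le1$ be supported on $\delta$-rough integers $m\sim M_1$, $n\sim M_2$. Then $\cS(a*b)=o(N/L^2)$, uniformly in $M_1,M_2,a,b$, where $*$ is Dirichlet convolution.
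\end{proposition}

\begin{proof}[Deduction of Proposition~\ref{main}]
Take $\kappa=1/4$, $s$ large, and $\delta=1/(8s)$. Since $V\asymp s/L$, Lemma~\ref{sieve} and Proposition~\ref{typeI} give
\[
\cS(1_\delta1_{(N,2N]})\ll (se^{-s}+o(1))N/L .
\]
It remains to remove the composite $\delta$-rough integers. Write these as $pn$ with $p$ the least prime factor, and let $p\sim M_1$ with $M_1$ a power of $2$. The ranges $M_1>N^{1/2-\delta}$ contain $O(\delta N/L)$ integers in all. In any other range, the upper bound sieve shows that there are $O_\delta(N/L^3)$ integers for which $n$ also has a prime factor in $(M_1,2M_1]$, and we discard them.

What is left is the restriction to $(N,2N]$ of a convolution $a*b$. Here $a$ is the indicator function of the primes $p\sim M_1$ with $p\ge N^\delta$, and $b$ that of the integers in $(N/2M_1,2N/M_1]$ without prime factors up to $2M_1$. Removing the restriction changes only the $O(H)$ intervals meeting an endpoint, apart from adding nonnegative terms to $\cS$. So Proposition~\ref{typeII} bounds each range by $o(N/L^2)$. There are $O(L)$ ranges, whence $\cS(F)\ll(se^{-s}+\delta+o(1))N/L$. Now let $s\to\infty$.
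\end{proof}

\section{Equidistribution in the base}

\subsection{Four quadratic forms}
Let $z_1,\dots,z_4\in\Z^2$ be primitive, pairwise non-proportional vectors of size $O(H)$, with indices taken modulo $4$. For $u\in\R^2$ put
\[
h_i=\det(z_i,z_{i+1}),\qquad s_i(u)=(u\cdot z_i)(u\cdot z_{i+1}),
\]
and suppose that $|h_i|<H$.

\begin{lemma}\label{forms}
Up to a scalar, the only linear relation among the forms $s_i$ is
\begin{equation}\label{rel}
h_3s_1+h_4s_2+h_1s_3+h_2s_4=0 .
\end{equation}
For $j\ge2$ the forms $s_1^j,\dots,s_4^j$ are linearly independent.
\end{lemma}

\begin{proof}
Regard $z_i$ as a linear form in $u$, and let $\Delta=\det(z_1,z_3)$. Then $h_3z_1+h_4z_3=-\Delta z_4$ and $h_2z_1+h_1z_3=\Delta z_2$, which give (\ref{rel}). The forms $s_1,s_2,s_3$ are independent, since $z_2$ divides the first two and not the third. A relation among the $j$-th powers reads
\[
z_2^j(a_1z_1^j+a_2z_3^j)=-z_4^j(a_3z_3^j+a_4z_1^j).
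\]
If it is nontrivial, then $z_4^j$ is a combination of $z_1^j$ and $z_3^j$. This is impossible for $j\ge2$.
\end{proof}

For $k\in\Z^r$ let $\widehat\Phi_h(k)$ be the Fourier coefficient of the conditional expectation of $\Phi_h$ on the factor $\T^r$. For nonzero $h,h'$ define
\[
\cE(h,h')=\bigg(\sum_{k\ne0,\ h'\mid hk}|\widehat\Phi_h(k)|^2\bigg)^{1/2}\le1 .
\]
For $0<|h|<H$ the frequencies $|k|>H^C$ contribute at most $H^{-1}$ to $\sum|\widehat\Phi_h(k)|^2$, by H\"older continuity. For any other $k\ne0$ there are $O(H^{1/2})$ divisors $h'$ of $hk$. Hence
\begin{equation}\label{Esum}
\sum_{0<|h'|<H}\cE(h,h')^2\ll H^{1/2}.
\end{equation}
Call a nonzero quadruple $(k_i)\in(\Z^r)^4$ \emph{resonant} if $\sum k_is_i=0$ identically. By Lemma~\ref{forms} such a quadruple is determined by any one of its entries, and $h_1k_1=h_3k_3$. So Cauchy's inequality and Parseval's identity give
\begin{equation}\label{res}
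\sum_{(k_i)\ \mathrm{resonant}}\ \prod_i|\widehat\Phi_{h_i}(k_i)|\le\cE(h_1,h_3).
\end{equation}

\subsection{Sums over one progression}
Put $P=H^{10}$. For $\gamma\in SL_2(\Z)$ with rows $u,w$ define
\[
l_i(\gamma)=(u\cdot z_{i+1})(w\cdot z_i),\qquad
D(\gamma)=\prod_i\Phi_{h_i}(S^{l_i(\gamma)}y)-\prod_i\rho(h_i).
\]
The matrices with a given first row $u$ have second rows $w+tu$, $t\in\Z$. We call them $\gamma_t$. Note that $l_i(\gamma_t)=l_i(\gamma_0)+ts_i(u)$.

\begin{lemma}\label{inverse}
Let $\cP$ be an arithmetic progression with difference $q$ and at most $U$ terms, where $U$ exceeds a fixed positive power of $N$.

{\rm(i)} If $|h|<H$ and $|\sum_{n\in\cP}(\Phi_h(S^ny)-\rho(h))|>U/P$, then
\[
\|q^jk\cdot\alpha\|\le P^CU^{-j}
\]
for some $1\le j\le C$ and some $k\in\Z^r$ with $0<|k|\le P^C$.

{\rm(ii)} If $|\sum_{t\in\cP}D(\gamma_t)|>|\cP|\,\cE(h_1,h_3)+U/P$, then
\[
\|q^jk(u)\cdot\alpha\|\le P^CU^{-j}
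\]
for some $1\le j\le C$ and some nonzero $\Z^r$-valued binary form $k(\cdot)$ of degree $2j$, with coefficients of size at most $P^C$.
\end{lemma}

\begin{proof}
We prove (ii). Part (i) is the same argument with one function in place of four, and then there are no resonances.

\emph{Case} (I). Replace each $\Phi_{h_i}$ by a Fej\'er mean of degree $P^C$. This changes it by at most $P^{-2}$, preserves its mean, and does not increase the size of its Fourier coefficients. Expand the product over quadruples of characters $k_i\in\Z^d$. The zero quadruple gives $\prod\rho(h_i)$, and the resonant quadruples of $A$-invariant characters are covered by (\ref{res}). So some other quadruple satisfies
\begin{equation}\label{large}
\bigg|\sum_{t\in\cP}e\Big(\sum_ik_i\cdot S^{l_i(\gamma_t)}y\Big)\bigg|\ge UP^{-C}.
\end{equation}
With $J=A-I$ we have $S^ny=y+\sum_{l\ge1}\binom nlJ^{l-1}(Jy+\beta)$. Let $j\ge1$ be least such that $k_iJ^j=0$ for all $i$. The characters $k_i'=k_iJ^{j-1}$ are invariant and not all zero, and we regard them as elements of $\Z^r$. The phase in (\ref{large}) is a polynomial in $t$ of degree at most $j$. Its coefficient of $t^j$, multiplied by $j!$, is $\sum_is_i(u)^jk_i'\cdot\alpha$ modulo $1$. The form $\sum k_i's_i^j$ is nonzero: for $j\ge2$ by Lemma~\ref{forms}, and for $j=1$ because the quadruple is not resonant. The result follows from Lemma~\ref{weyl}(i).

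\emph{Case} (II). After conjugating $a$ and translating the functions we may assume that $y=\Gamma$. Let $\operatorname{pr}:G\to\R^r$ be the abelianization, with $\operatorname{pr}(\Gamma)=\Z^r$. Let $E\subset\R^4$ be the hyperplane $\sum h_{i+2}x_i=0$. By Lemma~\ref{forms} it is spanned by the vectors $(s_i(u'))_i$ with $u'\in\R^2$. Define
\[
\widetilde G=\Big\{(g_i)\in G^4:\ \sum_ih_{i+2}\operatorname{pr}(g_i)=0\Big\},\qquad\widetilde\Gamma=\widetilde G\cap\Gamma^4 .
\]
This is a connected $H^C$-rational subgroup, with Lie algebra $E\otimes\mathfrak g+\R^4\otimes[\mathfrak g,\mathfrak g]$. As the forms $s_i^2$ are independent, the coordinatewise products of two vectors of $E$ span $\R^4$. It follows that $[\widetilde G,\widetilde G]=[G,G]^4$. Thus every nontrivial horizontal character of $\widetilde G/\widetilde\Gamma$ has the form $\sum k_i\cdot\operatorname{pr}(g_i)$, where $k_i\in\Z^r$ and $\sum k_is_i\ne0$. If the character has size at most $P^C$, we may choose the $k_i$ of size $P^{C'}$.

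By (\ref{rel}) the bilinear form $\sum h_{i+2}(u\cdot z_{i+1})(w\cdot z_i)$ is alternating, so it is a multiple of $\det\gamma=1$. Hence $\sum h_{i+2}l_i(\gamma)$ is a constant of size $O(H^3)$. We can therefore choose integers $o_i\ll H^C$ such that $(l_i(\gamma)-o_i)_i\in E$ for all $\gamma$. Then
\[
t\mapsto\big(a^{l_i(\gamma_t)-o_i}\big)_i
\]
is a linear sequence in $\widetilde G$, on which we are evaluating the function $\bigotimes_i\Phi_{h_i}\circ S^{o_i}$. This function has H\"older norm $O(H^C)$, so it is within $P^{-2}$ of a function with Lipschitz norm $P^C$. To integrate it over $\widetilde G/\widetilde\Gamma$, integrate first along $[G,G]^4$ and then expand on the horizontal torus. By (\ref{res}) the integral differs from $\prod\rho(h_i)$ by at most $\cE(h_1,h_3)$. So the sequence, restricted to $\cP$, is not $P^{-C}$-equidistributed, and $|\cP|\ge U/(2P)$. Lemma~\ref{nil} gives the result with $j=1$.
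\end{proof}

\subsection{Exceptional progressions are rare}

\begin{lemma}\label{rare}
Let $B$ in (\ref{DB}) be sufficiently large.

{\rm(i)} Let $1/2\le Q\le N^{1/2}$, $U=2N/Q$ and $|h|<H$. There are at most $Q/P$ moduli $q\sim Q$ for which some progression satisfies the hypothesis of Lemma~\ref{inverse}{\rm(i)}.

{\rm(ii)} Let $M_1,M_2$ be as in Proposition~\ref{typeII}, $1/2\le Q\le N^{\delta/2}$ and $U=2M_2/(M_1Q)$. There are at most $QM_1^2/P$ pairs $q\sim Q$, $u\in[0,2M_1]^2$ for which some progression satisfies the hypothesis of Lemma~\ref{inverse}{\rm(ii)}.
\end{lemma}

\begin{proof}
Suppose that (ii) fails. By the pigeonhole principle, one $j$ and one form $k(\cdot)$ serve for at least $QM_1^2P^{-C}$ pairs. So for at least $M_1^2P^{-C}$ vectors $u$ they serve for at least $QP^{-C}$ moduli $q$. For each such $u$ there is an integer $1\le e\le P^C$ with
\[
\|e\,k(u)\cdot\alpha\|\le P^C(M_1/M_2)^j .
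\]
This follows from Lemma~\ref{weyl}(ii) in the variable $q$ if $Q$ exceeds a large power of $P$; otherwise take $e=q^j$. We may assume that $e$ does not depend on $u$.

Choose $u^*=(1,i)$ with $0\le i\le2j$ and $k(u^*)\ne0$. Some line in the direction $u^*$ contains at least $M_1P^{-C}$ of our vectors. Along it $e\,k(u)\cdot\alpha$ is a polynomial of degree $2j$ with leading coefficient $e\,k(u^*)\cdot\alpha$. Lemma~\ref{weyl}(ii) gives $1\le e'\le P^C$ with
\[
\|e'e\,k(u^*)\cdot\alpha\|\le P^C(M_1M_2)^{-j},
\]
which contradicts (\ref{DB}). Part (i) needs only the first of these two steps.
\end{proof}

\section{Theorem \ref{thm2}: linear sums}

\begin{proof}[Proof of Proposition~\ref{typeI}]
By (\ref{CS}) and (\ref{corr}) it is enough to show that
\begin{equation}\label{lin}
\sum_hW(h)\sum_{n\sim N}\nu(n)\nu(n+h)\Phi_h(S^ny)=o(NH).
\end{equation}
The term $h=0$ is $\ll NL^{O(1)}$. For $h\ne0$ expand $\nu(n)\nu(n+h)$ into residue classes to moduli $q\le N^{1/2}$. The total weight attached to $q$ is $O(L^2\tau(q)^2)$. By Lemma~\ref{rare}(i) and Cauchy's inequality, we may replace $\Phi_h(S^ny)$ by $\rho(h)$ in the inner sum with an error $O(NL^{O(1)}P^{-1/2})$. Also
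\[
\sum_{n\sim N}\nu(n)\nu(n+h)=N\sum_q\widehat\nu(q)^2c_q(h)+O(N^{3/4}).
\]
Since $|c_q(h)|\le(q,h)$, the moduli $q>R$ contribute
\[
\ll N\sum_{q>R}q^{-7/4}\sum_{0<|h|<H}(q,h)\ll NHR^{-1/2}
\]
to (\ref{lin}). For fixed $q$, (\ref{spec}) shows that $H^{-1}\sum_hW(h)c_q(h)\rho(h)$ tends to $\sum_{(b,q)=1}\sigma(\{b/q\})=0$. Letting $R\to\infty$ proves (\ref{lin}).
\end{proof}

\section{Theorem \ref{thm2}: bilinear sums}

In this section we prove Proposition~\ref{typeII}. Implied constants may depend on $\delta$. Take $\nu$ from Lemma~\ref{sieve} with $\kappa=\delta/100$ and $s=2$. It is $\gg L$ on the $\delta$-rough integers. After rescaling we may therefore assume that $|a_m|\le\nu(m)$ and $|b_n|\le\nu(n)$, and we have to prove that $\cS(a*b)=o(N)$.

\subsection{The determinant graph}
Let $\cR=(M_1,2M_1]\times(M_2,2M_2]$. For lattice points $v=(m,n)$ and $v'=(m',n')$ of $\cR$ put $\nu(v)=\nu(m)\nu(n)$, $\chi(v)=a_m\overline{b_n}$, and
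\[
\cM(v,v')=W(h)\langle\xi(mn'),\xi(m'n)\rangle=W(h)\Phi_h(S^{m'n}y),\qquad h=\det(v,v').
\]
This kernel is Hermitian, and (\ref{CS}) becomes
\[
\cS(a*b)^2\ll\frac NH\sum_{v,v'}\chi(v)\overline{\chi(v')}\cM(v,v').
\]
If $\chi(v)\ne0$ and $v$ is imprimitive, its coordinates have a common factor greater than $H$, which forces $h=0$. The terms with $h=0$ have total size $O(NL^{O(1)})$. So we may restrict to primitive vectors in $\cR$, which we call \emph{vertices}. Let $\mathcal Q$ be the restricted double sum. We need $\mathcal Q=o(NH)$.

A vertex $v$ and the value of $\det(v,v')$ determine $v'\in\cR$, because two solutions differ by a multiple of $v$. Also $\det(v,v')/(mm')$ is the difference of the slopes of $v'$ and $v$. Hence $|\det(v',v'')|\le8H$ whenever $\cM(v,v')\cM(v,v'')\ne0$. Two applications of Cauchy's inequality give
\begin{equation}\label{box}
|\mathcal Q|^4\le\Big(\sum_v\nu(v)\Big)^2\Big(\sum_{|\det(v',v'')|\le8H}\nu(v')\nu(v'')\Big)\,\cC,
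\end{equation}
where
\[
\cC=\sum_{v_1,\dots,v_4}\ \prod_i\nu(v_i)\cM(v_i,v_{i+1}).
\]
We have $\sum_v\nu(v)\ll N$. We shall show that the second sum in (\ref{box}) is $O(NH)$ and that
\begin{equation}\label{goal}
\cC=o(NH^3).
\end{equation}
This will prove the proposition.

A \emph{cycle} is a quadruple of vertices $v_i=(m_i,n_i)$ with $|h_i|<H$, where $h_i=\det(v_i,v_{i+1})$. It is determined by one vertex together with the determinants along the edges of any tree on the four indices, and these determinants are $O(H)$. So there are $O(NH^3)$ cycles. Those with a repeated vertex contribute $O(NH^2L^{O(1)})$ to $\cC$, by H\"older's inequality. In \S\S5.2--5.3 cycles have distinct vertices.

Let $\gamma\in SL_2(\Z)$ be the matrix with first column $v_1$ whose first row $u=(u_1,u_2)$ satisfies $0\le u_2<u_1$. Write $v_i=\gamma z_i$. Then $z_1=(1,0)$, and $\mathbf z=(z_1,\dots,z_4)$ is as in \S3.1. There are $O(H^6)$ possibilities for $\mathbf z$, and the cycles with a given $\mathbf z$ correspond to the matrices in
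\[
\Omega(\mathbf z)=\{\gamma\in SL_2(\Z):\ 0\le u_2<u_1,\ \gamma z_i\in\cR\text{ for all }i\}.
\]
Pairs of distinct vertices with determinant $O(H)$ are described in the same way, by $\mathbf z=(z_1,z_2)$.

\subsection{The sieve weights}

\begin{lemma}\label{weights}
For such a pair or quadruple $\mathbf z$,
\[
\sum_{\gamma\in\Omega(\mathbf z)}\prod_i\nu(\gamma z_i)=|\Omega(\mathbf z)|\,\fS(\mathbf z)+O(N^{1-\delta/10}).
\]
Put $\Delta=\prod_{i<j}\det(z_i,z_j)$ and $\eta(\mathbf z)=\prod_{p\mid\Delta}(1+p^{-1/2})$. Then for every $R\ge1$,
\[
\fS(\mathbf z)\ll\eta(\mathbf z),\qquad\fS(\mathbf z)=\fS_R(\mathbf z)+O(R^{-1/4}\eta(\mathbf z)),
\]
where $\fS_R=O_R(1)$ is invariant under $SL_2(\Z)$ and depends only on $\mathbf z$ modulo $R!$.
\end{lemma}

\begin{proof}
The first row $u$ lies in the convex polygon defined by $0\le u_2<u_1$ and $u\cdot z_i\sim M_1$. Since $w\cdot z_i=(w_1/u_1)(u\cdot z_i)+z_{i,2}/u_1$, the admissible values of $t$ for a primitive $u$ form an interval of length $\ell(u)+O(1)$, where
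\[
\ell(u)=M_2\max\Big(0,\ \min_i\frac2{u\cdot z_i}-\max_i\frac1{u\cdot z_i}\Big).
\]
This function is $O(M_2/M_1)$ and has Lipschitz constant $O(HM_2/M_1^2)$. To prescribe $\gamma$ modulo $q$ is to prescribe $u$ and $t$ modulo $q$. Detect primitivity by M\"obius inversion and compare the sum over $u$ with an integral. We find that each class of $SL_2(\Z/q\Z)$ contains the same number of elements of $\Omega(\mathbf z)$, up to an error
\[
O(M_1^2+HLM_2)=O(N^{1-\delta/2}).
\]
Now expand the at most eight factors $\nu(u\cdot z_i)$, $\nu(w\cdot z_i)$ into divisor sums. There are at most $N^{8\kappa}$ terms, each involving at most $N^{24\kappa}$ classes. This gives the asymptotic formula, with $\fS(\mathbf z)$ the mean of $\prod\nu(\gamma z_i)$ over $SL_2(\Z/q\Z)$, where $q$ is a squarefree period of $\nu$.

Expand these factors instead into Ramanujan sums. The mean of each term is a product over primes $p$ of the means over $SL_2(\mathbb F_p)$ of $\prod_{\lambda\in I}c_p(\lambda)$, where $I$ is a set of the linear forms $u\cdot z_i$, $w\cdot z_i$. Each form vanishes with probability $1/(p+1)$. So for nonempty $I$ the local mean is $O(p^{|I|-1})$, and it is $O(1/p)$ if $|I|=1$. If $p\nmid\Delta$, then at most one form in $u$ and one form in $w$ can vanish, and two forms vanish with probability $O(p^{-2})$. In this case the local mean is $O(1)$.

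Using $\widehat\nu(q)\ll q^{\ve-1}$, we see that the terms whose moduli have least common multiple $q$ contribute $O(q^{-7/4}(q,\Delta))$, and $q$ is squarefree. Let $\fS_R$ be the sum of the terms with $q\le R$. Since $\sum_q\mu^2(q)q^{-3/2}(q,\Delta)\ll\eta(\mathbf z)$, the lemma follows.
\end{proof}

The function $\prod_{p\mid h}(1+p^{-1/2})$ has bounded moments on $0<|h|\le8H$. Any one of the six determinants of a cycle can be included in a tree. So H\"older's inequality gives
\begin{equation}\label{eta}
\sum_{\mathrm{pairs}}\eta\ll NH,\qquad\sum_{\mathrm{cycles}}\eta\ll NH^3 .
\end{equation}
The first estimate and Lemma~\ref{weights} show that the second sum in (\ref{box}) is $O(NH)$, its diagonal terms being $O(NL^{O(1)})$.

\subsection{Removing the orbit}
We claim that
\begin{equation}\label{remove}
\cC=\sum_{\mathrm{cycles}}\ \prod_i\nu(v_i)W(h_i)\rho(h_i)+o(NH^3).
\end{equation}
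Since $m_{i+1}n_i=l_i(\gamma)$, it is enough to bound
\begin{equation}\label{diff}
\sum_{\mathbf z}\sum_u\prod_i\nu(u\cdot z_i)\bigg|\sum_{t:\ \gamma_t\in\Omega(\mathbf z)}D(\gamma_t)\prod_i\nu\big((w+tu)\cdot z_i\big)\bigg| .
\end{equation}
Expand the last product into divisor sums. As $\gamma_tz_i$ is primitive, each term confines $t$ to at most one class to a modulus $q\le N^{4\kappa}$. The total weight attached to $q$ is $O(L^4\tau(q)^4)$.

Let $q\sim Q$ and $U=2M_2/(M_1Q)$, and let $n(u)$ be the number of admissible $t$. If $(q,u)$ is not one of the exceptional pairs of Lemma~\ref{rare}(ii), the sum of $D(\gamma_t)$ over the class is at most
\[
\frac{n(u)}q\,\cE(h_1,h_3)+\frac{2U}P
\]
in absolute value. For an exceptional pair it is at most $2U$. By Cauchy's inequality and the moments of the divisor function, the terms $2U/P$ and the exceptional pairs contribute $O(NL^{O(1)}P^{-1/2})$ for each $\mathbf z$. Their total contribution to (\ref{diff}) is therefore $O(NHL^{O(1)})$. The remaining terms contribute
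\[
\ll L^{O(1)}\sum_{\mathrm{cycles}}\cE(h_1,h_3)\prod_i\nu(m_i)
\ll L^{O(1)}(NH^{5/2})^{1/2}(NH^3)^{1/2}.
\]
Here we parametrized cycles by $v_1,h_1,h_2,h_3$, and used Cauchy's inequality and (\ref{Esum}). Since $C_1$ is large, (\ref{remove}) follows.

By Lemma~\ref{weights} and (\ref{eta}), we conclude that for every fixed $R$
\begin{equation}\label{dense}
\cC=\sum_{\mathrm{cycles}}\fS_R(v_1,\dots,v_4)\prod_iW(h_i)\rho(h_i)+O(R^{-1/4}NH^3)+o(NH^3).
\end{equation}
The $O(NH^2)$ cycles with a repeated vertex may now be put back.

\subsection{The spectral measure}
For a class $\mathbf c\in(\Z/q\Z)^2$ and vertices $v_1,v_3$ put
\[
\Theta(v_1,v_3)=\sum_{v_2\equiv\mathbf c\ (\mathrm{mod}\ q)}W(h_1)W(h_2)\,e(\theta h_1+\theta'h_2),
\]
where $v_2$ runs over vertices. Trivially $\sum_{v_1,v_3}|\Theta|\ll NH^2$.

\begin{lemma}\label{irr}
For fixed $q$ and fixed irrational $\theta$ we have $\sum_{v_1,v_3}|\Theta(v_1,v_3)|=o(NH^2)$, uniformly in $\theta'$, $\mathbf c$, $M_1$ and $M_2$.
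\end{lemma}

\begin{proof}
There are $O(N/d^2)$ points $v_2\in\cR$ whose coordinates have greatest common divisor $d$. Each has $O(H)$ vertices $v$ with $|\det(v,v_2)|<H$. So, with a total error $O(NH^2/R')$, we may replace the primitivity of $v_2$ by the condition that no prime up to $R'$ divides it. This condition is periodic and $R'$ is arbitrary. After changing $q$ we may therefore let $v_2$ run over all points of $\cR$ in a class modulo $q$.

Put $Z=H^{1/4}$. For each $v_3$, Dirichlet's theorem gives a primitive vector $v_0=(m_0,n_0)$ with
\[
1\le m_0\le M_1/Z,\qquad|\det(v_0,v_3)|\le2Z .
\]
A line in the direction $v_0$ contains $O(M_1/m_0)$ lattice points of $\cR$. So a given $v_0$ arises from $O(ZM_1/m_0)$ vertices $v_3$, and for given $m_0$ there are $O(m_0M_2/M_1)$ possible $n_0$. Hence only $O(N/Z)$ vertices $v_3$ have $m_0\le M_1/Z^2$, and these are negligible.

Fix any other $v_3$ and put $Z'=Hm_0/M_1$, so that $Z^2\le Z'\le H/Z$. Comparing slopes shows that $\det(v,v_0)\ll Z'$ for every $v\in\cR$ with $\det(v,v_3)\ll H$. Thus the relevant points $v_2$ lie on $O(Z')$ lines in the direction $v_0$. On each line they form a progression with difference $qv_0$, along which $W(h_1)W(h_2)$ has bounded variation. Summing the geometric series gives
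\[
\Theta(v_1,v_3)\ll H\min\Big(1,\frac1{Z\|q\theta j+\theta''\|}\Big),\qquad j=\det(v_1,v_0),
\]
where $\theta''=q\theta'\det(v_0,v_3)$ does not depend on $v_1$. Here $j\ll Z'$, and each $j$ arises from $O(M_1/m_0)=O(H/Z')$ vertices $v_1$. Since $q\theta$ is irrational and $Z,Z'\to\infty$, the mean of the minimum over $j$ tends to $0$, uniformly in $\theta''$. So the sum over $v_1$ is $o(H^2)$, as required.
\end{proof}

\begin{proof}[Completion of the proof of Proposition~\ref{typeII}]
In (\ref{dense}) express $\rho(h_1)\rho(h_2)$ by (\ref{spec}), and split $v_2$ into classes modulo $q=R!$. There are $O(H)$ choices of $v_4$ for given $v_1$. So the main term is
\[
\ll_RH\sum_{\mathbf c}\int_\T\int_\T\sum_{v_1,v_3}|\Theta(v_1,v_3)|\,d\sigma(\theta)\,d\sigma(\theta').
\]
Almost every $\theta$ with respect to $\sigma$ is irrational, so this is $o(NH^3)$ by Lemma~\ref{irr} and dominated convergence. Letting $R\to\infty$ gives (\ref{goal}). This proves Proposition~\ref{typeII}, and with it Proposition~\ref{main}.
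\end{proof}

\section{Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By (\ref{Dio}), $k\cdot\alpha$ is never an integer for $k\ne0$, and $\|k\cdot\alpha\|\gg\exp(-L^{1/2})$ for $0<|k|\le L^B$. So (\ref{DB}) holds for all large $N$. If $T$ is ergodic, Proposition~\ref{main} gives $\sum_{p\sim N}\xi(p)=o(N/L)$. Summing over dyadic intervals and approximating by the functions of \S2.1 proves (\ref{PNT}).

Conversely, assume (\ref{PNT}) and let $F$ be a bounded invariant function. Multiply (\ref{PNT}) by $F(\omega)$ and integrate. This gives $\int fF\,dm=\int f\,dm\int F\,dm$ for all continuous $f$, so $F$ is constant.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm1} and \ref{thm3}]
Both flows have the form (\ref{ext}) with $K=\T$ and a base of type (I), for which $r=1$ and the frequency is $\alpha$. The flow of Theorem~\ref{thm3} is uniquely ergodic by \cite[Theorem 2.1]{Fur61}, because the increment of $x_{j+1}$ is Lipschitz and has nonzero degree in $x_j$. So the assertions under (\ref{Dio}) follow from Theorem~\ref{thm2}.

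For an arbitrary irrational $\alpha$, take $N=q^2$ with $q$ the denominator of a convergent of $\alpha$. Then $\|k\alpha\|\ge1/(2q)$ for $0<|k|<q$, so (\ref{DB}) holds for every $B$ once $q$ is large. By Proposition~\ref{main} the points $T^p\omega$ with $p\sim N$ become equidistributed along this sequence of $N$. In particular the orbit at prime times is dense.
\end{proof}

\section{Appendix I: the sieve weights}

\begin{proof}[Proof of Lemma~\ref{sieve}]
We use the fundamental lemma of the sieve \cite[Lemma 6.3]{IwaKow} in the following form. For a set of primes below $D^{1/s}$ there are upper and lower bound sieve weights $\lambda_d^\pm$. They are bounded by $1$, are supported on squarefree $d\le D$ composed of those primes, and satisfy
\[
\sum_d\frac{\lambda_d^\pm}d=(1+O(e^{-s}))\prod_p\Big(1-\frac1p\Big).
\]
Put $Z_0=\exp(L^{1/3})$ and $D=N^{\kappa/2}$. Let $\nu_1$ and $\nu_2$ be the upper bound sieves $\sum_{d\mid n}\lambda_d^+$ for the primes below $Z_0$ and for those in $[Z_0,N^\delta)$ respectively. Set $\nu=V^{-1}\nu_1\nu_2$. Then $\nu\ge V^{-1}1_\delta$ and $\lambda_d\ll L$. Both $\nu$ and $V^{-1}1_\delta$ have mean $1+O(e^{-s})$ on $(N,2N]$, which gives the last assertion.

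Since $1_{d\mid n}=d^{-1}\sum_{q\mid d}c_q(n)$, we have $\widehat\nu(q)=\sum_{q\mid d}\lambda_d/d\ll L^2/q$. This suffices for $q\ge Z_0$. For $q<Z_0$, the number $\widehat\nu(q)$ is the mean of $\nu(n)e(n/q)$ over a period. It therefore equals $V^{-1}$, times the mean of $\nu_2$, times the mean of $\nu_1(n)e(n/q)$. In the last mean we may replace $\nu_1$ by the indicator function which it majorizes, with an error $O(\exp(-\kappa L^{2/3}/2))$. That mean is thus
\[
\frac{\mu(q)}{\phi(q)}\prod_{p<Z_0}\Big(1-\frac1p\Big)+O(Z_0^{-2}),
\]
where $\phi$ is Euler's function. Hence $\widehat\nu(q)\ll1/\phi(q)$.
\end{proof}

\section{Appendix II: preliminaries on polynomial sequences}

The results below are quoted from Green and Tao \cite{GT1}. The first consists of Lemmas 4.4 and 4.5 there.

\begin{lemma}\label{weyl}
For $j\ge1$ there is $C=C(j)$ with the following property. Let $0<\eta<1/2$, let $I$ be an interval of at least $\eta^{-C}$ integers, and let $F(t)=\theta t^j+\cdots$ be a real polynomial of degree at most $j$.

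{\rm(i)} If $|\sum_{t\in I}e(F(t))|\ge\eta|I|$, then $\|k\theta\|\le\eta^{-C}|I|^{-j}$ for some integer $1\le k\le\eta^{-C}$.

{\rm(ii)} If $\ve\le\eta/4$ and $\|F(t)\|\le\ve$ for at least $\eta|I|$ values $t\in I$, then $\|k\theta\|\le\eta^{-C}\ve|I|^{-j}$ for some integer $1\le k\le\eta^{-C}$.
\end{lemma}

A finite sequence in a nilmanifold is \emph{$\eta$-equidistributed} if the average along it of every Lipschitz function $F$ is within $\eta\|F\|_{\mathrm{Lip}}$ of $\int F$. A \emph{horizontal character} is a continuous homomorphism $G\to\T$ which is trivial on $\Gamma$. The next lemma is the case of linear sequences of \cite[Theorem 2.9]{GT1}.

\begin{lemma}\label{nil}
Let $0<\eta<1/2$, let $G/\Gamma$ have an $\eta^{-1}$-rational Mal'cev basis, and let $g_0,g_1\in G$. If $(g_1^tg_0\Gamma)_{1\le t\le U}$ is not $\eta$-equidistributed, then there is a nontrivial horizontal character $\chi$ of size $O(\eta^{-C})$ with $\|\chi(g_1)\|\ll\eta^{-C}/U$. The constants depend only on $\dim G$.
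\end{lemma}

In \S3 this is applied to $H^C$-rational subgroups of a fixed group. By \cite[Proposition A.10 and Lemma A.17]{GT1}, these have Mal'cev bases whose rationality is bounded by a power of $H$. Their metrics are comparable with the ambient one up to a power of $H$.

\end{document}
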